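\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3.2cm]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\kk}{\mathfrak k}
\newcommand{\hq}{/\!\!/}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\ol}{\overline}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Non-compact K\"ahler quotients]{Non-compact K\"ahler quotients and the algebraicity of Hamiltonian actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Hamiltonian action of a complex reductive group on a K\"ahler space is meromorphic. No compactness, completeness or smoothness is assumed, and the momentum map need not be proper. In particular, the result applies to all holomorphic actions of semisimple groups on K\"ahler manifolds. For actions on algebraic varieties with arbitrary singularities, we show that every momentum map quotient, compact or not, arises from one of finitely many good quotients by removing a closed pluripolar set. As applications we obtain, for arbitrary Hamiltonian spaces, a Rosenlicht theorem, the meromorphy of quotient maps, and a Hilbert--Mumford criterion for properness.
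\end{abstract}
\maketitle

\section{Introduction and statement of main results}

Let a complex reductive group $G=K^\C$ act holomorphically on a complex space $X$ that carries a $K$-invariant K\"ahler structure $\omega$ and a momentum map $\mu\colon X\to\kk^*$. We call $X$ a \emph{Hamiltonian $G$-space}. By \cite{HL,HHL}, the open set $X(\mu)$ of points whose orbit closures meet $\mu^{-1}(0)$ has an analytic Hilbert quotient $X(\mu)\hq G$. The data $\omega$ and $\mu$ are transcendental, and a basic problem of the subject is to determine how much algebraic structure they impose on the action and on the quotient.

Under compactness assumptions the answers are known. If $X$ is a compact manifold, then the action extends meromorphically to a compactification of $G$, by theorems of Sommese \cite{Som}, Fujiki \cite{Fuj} and Lieberman \cite{Lie}. If $X$ is an algebraic $G$-variety with $1$-rational singularities and $\mu^{-1}(0)$ is compact, then Greb \cite{Gr1,Gr2}, generalising Heinzner and Migliorini \cite{HM}, proved that $X(\mu)$ is Zariski-open, that it has a projective good quotient, and that only finitely many such sets occur. He treated compact analytic Hilbert quotients of analytically Zariski-open subsets of normal varieties in \cite{Gr3}. These results rest on compactness, which enters through Hodge theory, cycle spaces and GAGA.

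Much less is known without compactness. Gilligan, Miebach and Oeljeklaus \cite{GMO} showed that each single orbit in a Hamiltonian $G$-manifold has analytic closure, and confirmed Huckleberry's conjecture that the isotropy groups are algebraic. This does not control the degeneration of families of orbits; see Example~\ref{ex:essential}. Stein spaces \cite{Hei,GM1} and products of a representation with a compact manifold \cite{PR} are well understood. On the other hand, non-compact momentum map quotients of algebraic varieties can be non-algebraic \cite{Gr1}, and the lack of a general result on the complement of $X(\mu)$ is pointed out in \cite[Sect.~5.C]{GM2}.

In this paper we remove compactness from both lines of work. Let $\ol G$ be a smooth projective compactification of $G$ whose boundary $\partial G$ is a divisor. We call a holomorphic $G$-action on $X$ \emph{meromorphic} if its graph
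\[
\Gamma=\{(g,x,gx)\mid g\in G,\ x\in X\}
\]
has complex-analytic closure in $\ol G\times X\times X$. For compact $X$ this says that the action extends to a meromorphic map $\ol G\times X\dashrightarrow X$.

\begin{thm}[Meromorphy of Hamiltonian actions]\label{thm:mero}
Let $G$ be a complex reductive group. The action of $G$ on any Hamiltonian $G$-space is meromorphic. In particular, every holomorphic action of a connected complex semisimple group on a K\"ahler manifold is meromorphic.
\end{thm}

Our second main result describes all momentum map quotients of algebraic varieties. Good quotients are allowed to be separated algebraic spaces.

\begin{thm}[Algebraicity of arbitrary momentum map quotients]\label{thm:alg}
Let $G=K^\C$ be a complex reductive group and let $X$ be an algebraic $G$-variety. There are finitely many $G$-invariant Zariski-open subsets $U_1,\dots,U_r$ of $X$, with good quotients $\pi_j\colon U_j\to U_j\hq G$, such that the following holds. For every $K$-invariant K\"ahler structure on $X$ and every momentum map $\mu$, there are an index $j$ and a closed pluripolar subset $P\subset U_j\hq G$ such that
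\begin{enumerate}
\item $X(\mu)=U_j\setminus\pi_j^{-1}(P)$,
\item $X(\mu)\hq G=(U_j\hq G)\setminus P$, and the quotient map is the restriction of $\pi_j$,
\item $P$ is empty if $\mu^{-1}(0)$ is compact.
\end{enumerate}
\end{thm}

There is no hypothesis on the singularities of $X$ or on the growth of $\omega$ at infinity. Part (3) contains the Zariski-openness, good quotient and finiteness statements of \cite[Thm.~1.1, Cor.~11.4]{Gr2}. We do not assert that the quotients are quasi-projective: by the surface discussed in \cite[Sect.~11]{Gr2}, this fails in our generality even for the trivial group. The set $P$ cannot be dispensed with, and it need not be analytic. In Example~\ref{ex:polar} it is an arbitrary compact polar subset of $\C$.

Both proofs start from one construction, given in Section~\ref{sec:tools}. The Kempf--Ness function on $G\times X$ may grow arbitrarily fast along $G$. We replace it by a function of logarithmic growth that has the same plurisubharmonicity property and is unchanged where the momentum map is below a given bound. The new function extends across $\partial G$. In Section~\ref{sec:mero} we give it a small logarithmic pole along $\Gamma$, and Theorem~\ref{thm:mero} follows from Siu's theorem on Lelong numbers.

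For Theorem~\ref{thm:alg}, call an open subset $\Omega$ of a variety $X$ \emph{generic} if its preimage under every morphism from an irreducible variety to $X$ is empty or has pluripolar complement. The first step, in Section~\ref{sec:generic}, uses the multiplier ideals of the truncated function.

\begin{thm*}[Genericity Theorem]
For every momentum map $\mu$ on an algebraic $G$-variety $X$, the set $X(\mu)$ is generic.
\end{thm*}

The second step, in Section~\ref{sec:envelope}, constructs the sets $U_j$ from a fixed finite system of \'etale slices. Genericity takes over the role that GAGA plays in the compact case.

In Part~\ref{part:app} we apply Theorem~\ref{thm:mero} to arbitrary Hamiltonian $G$-spaces. We construct generic geometric quotients for all algebraic subgroups of $G$, reductive or not (Theorem~\ref{thm:ros}). We show that the graphs of quotient maps, and the correspondences between different momentum map quotients, have analytic closure (Theorem~\ref{thm:maps}). Finally, we prove that properness can be tested on algebraic one-parameter subgroups (Theorem~\ref{thm:HM}).

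\part{Tools}

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Complex spaces and varieties}\label{sub:spaces}
Complex spaces are reduced, Hausdorff and second countable. Varieties are reduced, separated and of finite type over $\C$, and may be reducible. Topological terms refer to the classical topology unless the Zariski topology is named. The two closures of a constructible subset of a variety agree. Hence a constructible set that contains a neighbourhood of a point contains a Zariski neighbourhood of it. By the \emph{pieces} of a constructible set we mean the members of a finite decomposition into irreducible locally closed subvarieties. In an algebraic $G$-variety the set $\{(x,y)\mid y\in\ol{Gx}\}$ is constructible, being the fibrewise closure of a constructible set.

A subset of a variety or algebraic space is \emph{pluripolar} if its intersection with the smooth locus is locally pluripolar. Such sets have no interior, they are stable under countable unions, and they include the nowhere dense subvarieties. If $u\colon B'\to B$ is a dominant morphism of irreducible varieties, then by generic smoothness
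\begin{equation}\label{eq:polar}
E\subset B\text{ is pluripolar}\iff u^{-1}(E)\subset B'\text{ is pluripolar}.
\end{equation}

\subsection{Quotients}\label{sub:quot}
An \emph{analytic Hilbert quotient} of a holomorphic $G$-space $Z$ is an invariant locally Stein surjection $\pi\colon Z\to Q$ with $\mathscr O_Q=(\pi_*\mathscr O_Z)^G$. Preimages of subsets of $Q$ are called \emph{saturated}. We use the following facts from \cite{Snow,Hei,HMP}. The map $\pi$ sends closed invariant analytic sets to closed analytic sets, and disjoint ones to disjoint ones. Each fibre contains exactly one closed orbit, and this orbit has reductive isotropy. Every invariant neighbourhood of a closed orbit contains a saturated one. Moreover, the holomorphic form of Luna's fundamental lemma holds; see \cite[Sect.~5]{Snow} and \cite[Sect.~6]{Hei}.

\begin{lemma}\label{lem:luna}
Let $f$ be an equivariant, locally biholomorphic map between holomorphic $G$-spaces that have analytic Hilbert quotients. If $f$ maps a closed orbit bijectively onto a closed orbit, then it maps a saturated open neighbourhood of the first orbit biholomorphically onto a saturated open neighbourhood of the second.
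\end{lemma}

A \emph{good quotient} of an algebraic $G$-variety $U$ is an invariant affine morphism $\pi\colon U\to U\hq G$ to a separated algebraic space with $\mathscr O_{U\hq G}=(\pi_*\mathscr O_U)^G$. The associated holomorphic map is an analytic Hilbert quotient \cite{Luna}.

\subsection{Hamiltonian spaces}
We put $d^cf=-df\circ J$, so that $dd^c=2i\partial\bar\partial$. A K\"ahler structure $\omega$ is given by local potentials with pluriharmonic differences. In a local embedding, each potential is the restriction of a smooth strictly plurisubharmonic function. A momentum map is a smooth $K$-equivariant map $\mu\colon X\to\kk^*$ whose components satisfy $d\mu^\xi=\iota_{\xi_X}\omega$ on every $K$-stable complex submanifold. Closed invariant subspaces of Hamiltonian $G$-spaces are Hamiltonian.

By \cite{HL,HHL}, the closed orbits of $X(\mu)$ are those that meet $\mu^{-1}(0)$, the quotient $X(\mu)\hq G$ is homeomorphic to $\mu^{-1}(0)/K$, and $G_x=(K_x)^\C$ whenever $\mu(x)=0$.

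\section{Technical tools}\label{sec:tools}

\subsection{Plurisubharmonic functions}
We abbreviate plurisubharmonic to psh. A psh function on the complement of a hypersurface in a manifold extends across the hypersurface if it is locally bounded above near it. We also need the following four results.
\begin{enumerate}
\item[(P1)] \emph{Minimum principle} (Kiselman \cite{Kis}, Loeb \cite{Loeb}). Let $M$ be a manifold and $v$ a psh function on $G\times M$ with $v(kh,m)=v(h,m)$ for $k\in K$. If $\inf_{h\in G}v(h,\cdot)$ is finite, then it is psh on $M$.
\item[(P2)] (Siu \cite{Siu1}.) For $\varepsilon>0$, the set on which a psh function has Lelong number at least $\varepsilon$ is analytic.
\item[(P3)] (Nadel \cite{Nadel}.) For $u$ psh, the sheaf $\mathscr I(u)$ of holomorphic germs $f$ with $|f|^2e^{-u}$ locally integrable is coherent.
\item[(P4)] (Xia \cite[Thm.~1.1]{Xia2}; see \cite{Xia1} for the projective case.) Let $u$ be psh and $f$ holomorphic on a product $\Delta\times\Delta'$ of polydiscs. If $|f|^2e^{-u}$ is locally integrable, then so is its restriction to $\Delta\times\{s\}$ for all $s$ outside a pluripolar set.
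\end{enumerate}

\begin{rem}
Statement (P4) is used only for Theorem~\ref{thm:alg}. If it is replaced by Fubini's theorem, the same proofs go through with ``of measure zero'' in place of ``pluripolar''.
\end{rem}

\subsection{The Kempf--Ness function}
Let $X$ be a Hamiltonian $G$-space. Using the polar decomposition of $G$, define $\rho\colon G\times X\to\R$ by
\[
\rho(k\exp(i\xi),x)=\int_0^1\mu^\xi(\exp(it\xi)x)\,dt\qquad(k\in K,\ \xi\in\kk).
\]
The following properties are well known, cf.\ \cite{HH,Mun}.

\begin{lemma}\label{lem:KN}
\begin{enumerate}
\item We have $\rho(hg,x)=\rho(h,gx)+\rho(g,x)$.
\item The function $t\mapsto\rho(\exp(it\xi),x)$ is convex, with derivative $\mu^\xi(\exp(it\xi)x)$. It is strictly convex if $x\in X_\reg$ and $\xi_X(x)\ne0$.
\item Let $a\colon S\to X$ be a holomorphic map from a manifold such that $a^{-1}(X_\reg)$ is dense, and let $\varphi$ be a potential of $\omega$ near $a(S)$. Then
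$dd^c\bigl(\rho(g,a(s))+\varphi(a(s))\bigr)$
is the pull-back of $\omega$ under the map $G\times S\to X$, $(g,s)\mapsto g\,a(s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By continuity we may work on $X_\reg$. Part (1) is the cocycle identity of \cite[Sect.~3]{Mun}. Part (2) follows from $d\mu^\xi(J\xi_X)=\omega(\xi_X,J\xi_X)$.

For (3), let $\alpha,p\colon G\times X_\reg\to X_\reg$ be the action and the projection. We must show that $\eta=\alpha^*\omega-p^*\omega-dd^c\rho$ vanishes. Let $K$ act by left translation on the first factor. Since $\rho$ is invariant, (1) and (2) give
\[
\iota_\xi dd^c\rho=d\bigl(d\rho(J\xi)\bigr)=d(\mu^\xi\circ\alpha)=\iota_\xi\alpha^*\omega\qquad(\xi\in\kk).
\]
Thus $\iota_\xi\eta=0$. As $\eta$ has type $(1,1)$, also $\iota_{J\xi}\eta=0$. Being closed, $\eta$ is therefore a pull-back from $X_\reg$ over each component of $G$. It vanishes on $\{k\}\times X_\reg$ for every $k\in K$, so it is zero.
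\end{proof}

\subsection{Truncation}
Fix an embedding $G\subset\mathrm{SL}_N(\C)$ with $K\subset\mathrm{SU}(N)$, and put $\delta(g)=\log\|g\|$, using the operator norm. This function is continuous, psh, non-negative, subadditive and $K$-bi-invariant. The number $\delta(\exp i\xi)$ is the largest eigenvalue of the traceless Hermitian matrix $i\xi$. We may therefore choose an invariant inner product on $\kk$ with $|\xi|\le\delta(\exp i\xi)$. With the dual norm on $\kk^*$, Lemma~\ref{lem:KN}(2) gives
\begin{equation}\label{eq:lower}
\rho(h,x)\ge-|\mu(x)|\,\delta(h).
\end{equation}
For $C>0$ we define
\[
\rho_C(g,x)=\inf_{h\in G}\bigl(\rho(hg,x)+C\delta(h)\bigr).
\]
This is a variant of Kiselman's partial Legendre transform \cite{Kis}. One may view it as a counterpart, for potentials, of Lerman's symplectic cut \cite{Ler}.

\begin{prop}\label{prop:cut}
For all $g,h\in G$ and all $x\in X$ with $|\mu(x)|\le C$, the following hold.
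\begin{enumerate}
\item $-C\delta(g)\le\rho_C(g,x)\le C\delta(g^{-1})$.
\item $\rho_C(g,x)\le\rho(g,x)$, with equality if $|\mu(gx)|\le C$.
\item $\rho_C(hg,x)\le\rho_C(g,x)+C\delta(h^{-1})$.
\end{enumerate}
Moreover, if $a$ and $\varphi$ are as in Lemma~\ref{lem:KN}(3) and $|\mu\circ a|\le C$, then $\rho_C(g,a(s))+\varphi(a(s))$ is a locally bounded psh function on $G\times S$.
\end{prop}

\begin{proof}
By \eqref{eq:lower} we have $\rho(hg,x)\ge-C\delta(h)-C\delta(g)$, which is the lower bound in (1). The choices $h=g^{-1}$ and $h=e$ in the infimum give the upper bounds in (1) and (2). If $|\mu(gx)|\le C$, then
\[
\rho(hg,x)+C\delta(h)=\rho(g,x)+\rho(h,gx)+C\delta(h)\ge\rho(g,x)
\]
by \eqref{eq:lower}, so equality holds in (2). Part (3) follows from the subadditivity of $\delta$.

Finally, $\rho(hg,a(s))+\varphi(a(s))+C\delta(h)$ is psh in $(h,g,s)$ by Lemma~\ref{lem:KN}(3), and it is invariant under $h\mapsto kh$ for $k\in K$. The last assertion follows from (P1) and (1).
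\end{proof}

\part{Proofs of the main results}

\section{The action is meromorphic}\label{sec:mero}

We realise $\Gamma$ locally as an upper level set of Lelong numbers. The use of (P2) in extension problems goes back to Siu \cite{Siu1,Siu2}.

\begin{proof}[Proof of Theorem~\ref{thm:mero}]
The graph $\Gamma$ is closed and analytic in $G\times X\times X$. Fix $(p,x_0,y_0)\in\partial G\times X\times X$. We show that $\ol\Gamma$ is analytic near this point.

\smallskip\emph{Step 1: a pole along the diagonal.}
Let $B_r\subset\C^n$ be the ball of radius $r$ about $0$. Identify a neighbourhood of $y_0$ with a closed analytic subset of $B_4$, in such a way that $y_0=0$ and that a smooth strictly psh function $\psi$ on $B_4$ restricts to a potential of $\omega$. Let $V_r$ be the part of this neighbourhood lying in $B_r$. Then $V_3$ is relatively compact in $X$.

Choose a smooth function $0\le\chi\le1$ with compact support in $B_3$ and with $\chi=1$ on $B_2$, and put $\theta(z,w)=\chi(z)\log|z-w|$. For small $\varepsilon>0$,
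\begin{equation}\label{eq:theta}
\psi(z)+|w|^2+\varepsilon\theta(z,w)\quad\text{is psh on }B_3\times B_1 .
\end{equation}
Indeed, $\theta$ is psh where $|z|<2$, and it is smooth with bounded second derivatives where $|z|>3/2$. We restrict $\theta$ to $V_3\times B_1$ and extend it by zero to $X\times B_1$. The result is bounded above. It vanishes outside $Z\times B_1$, where $Z=V_3\cap\operatorname{supp}\chi$ is compact and hence closed in $X$.

\smallskip\emph{Step 2: a psh function that detects the graph.}
Let $U$ be a relatively compact open neighbourhood of $x_0$ on which $\omega$ has a potential $\varphi$, and let $a\colon S\to U$ be a resolution of singularities. Choose $C>0$ with $|\mu|\le C$ on $U\cup V_3$. On $G\times S\times B_1$ define
\[
\Psi(g,s,w)=\rho_C(g,a(s))+\varphi(a(s))+|w|^2+\varepsilon\,\theta(g\,a(s),w).
\]
On the open set $\{g\,a(s)\notin Z\}$ the last term vanishes, and $\Psi$ is psh by Proposition~\ref{prop:cut}. On the open set $\{g\,a(s)\in V_3\}$ we have $\rho_C=\rho$ by Proposition~\ref{prop:cut}(2). By Lemma~\ref{lem:KN}(3), the first two terms then differ from $\psi(g\,a(s))$ by a pluriharmonic function, and $\Psi$ is psh by \eqref{eq:theta}. These two open sets cover $G\times S\times B_1$, so $\Psi$ is psh.

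Consider the closed submanifold
\[
\Gamma'=\{(g,s,w)\mid g\,a(s)\in V_1,\ w=g\,a(s)\}\subset G\times S\times B_1 .
\]
Near a point of $\Gamma'$ we have $\Psi=\varepsilon\log|g\,a(s)-w|+O(1)$, and away from $\Gamma'$ the function $\Psi$ is locally bounded. Thus its Lelong number is $\varepsilon$ on $\Gamma'$ and zero elsewhere.

\smallskip\emph{Step 3: extension to the boundary.}
Let $D\subset\ol G$ be a small neighbourhood of $p$ in which $\partial G$ has an equation $t=0$. The entries of $g^{-1}$ are rational functions on $\ol G$ with poles only on $\partial G$. Hence $\delta(g^{-1})\le-m\log|t|+O(1)$ on $D\cap G$ for some $m$. By Proposition~\ref{prop:cut}(1), the function $\Psi+Cm\log|t|$ is locally bounded above near $\{t=0\}$. It therefore extends to a psh function on $D\times S\times B_1$.

By (P2), the set $E$ on which the extension has Lelong number at least $\varepsilon$ is analytic. By Step 2, $E\setminus\{t=0\}$ is the part of $\Gamma'$ over $D$. The closure of this part is the union of the components of $E$ not contained in $\{t=0\}$, so it is analytic. Its image under the proper map $\mathrm{id}\times a\times\mathrm{id}$ is $\ol\Gamma\cap(D\times U\times V_1)$, which is analytic by Remmert's theorem. This proves the first assertion.

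If $X$ is a K\"ahler manifold and $G$ is connected and semisimple, we average the K\"ahler form over $K$. The $K$-action then has an equivariant momentum map because $\kk$ is semisimple, and the second assertion follows.
\end{proof}

The next example shows that meromorphy follows neither from the good behaviour of single orbits nor from the existence of slices.

\begin{ex}\label{ex:essential}
Glue two copies of $\C^2\times\C^*$ over $\{z\ne0\}$ by
\[
(z',w',u')=(z,\ w+e^{1/z},\ zu).
\]
Since $z=u'/u$ on the graph of the gluing map, this graph is closed, and we obtain a Hausdorff manifold $X$. The group $\C^*$ acts by multiplication on $u$ and $u'$. The action is free, all orbits are closed, and the action on each chart is algebraic.

However, $\Gamma$ contains the set $\{z'=z\ne0,\ w'=w+e^{1/z},\ u'=gzu\}$. By the Casorati--Weierstrass theorem, $\ol\Gamma$ contains all points with $g=\infty$ and $z=z'=0$. These form a set of dimension $4=\dim\Gamma$, so $\ol\Gamma$ is not analytic. By Theorem~\ref{thm:mero}, the action is not Hamiltonian for any K\"ahler form.
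\end{ex}

\section{The set of semistable points is generic}\label{sec:generic}

The goal of this section is the following result.

\begin{thm}[Genericity Theorem]\label{thm:generic}
Let $X$ be an algebraic $G$-variety with a $K$-invariant K\"ahler structure and a momentum map $\mu$. Let $f\colon B\to X$ be a morphism from an irreducible variety. Then $f^{-1}(X(\mu))$ is empty or has pluripolar complement.
\end{thm}

Replacing $G$ by its identity component does not change $X(\mu)$, so we assume in this section that $G$ is connected. For irreducible $X$, let $X_\gen$ be the Zariski-open set of points whose orbits have maximal dimension.

\subsection{Closed orbits of maximal dimension}

\begin{prop}\label{prop:stable}
If $X$ is irreducible and $\mu^{-1}(0)$ meets $X_\gen$, then $X\setminus X(\mu)$ is pluripolar.
\end{prop}

\begin{proof}
\emph{Step 1: reduction to a product.}
Let $\pi$ be the quotient map of $X(\mu)$. The open set $X(\mu)\setminus\pi^{-1}\pi(X(\mu)\setminus X_\gen)$ is non-empty. Its orbits are closed in $X(\mu)$, so they meet $\mu^{-1}(0)$ and have reductive isotropy. There are only countably many conjugacy classes of reductive subgroups $H\subset G$, and each set $\{x\mid G_x=H\}$ is constructible. By Baire's theorem we find a reductive subgroup $H$ and a smooth irreducible locally closed subvariety $\Sigma\subset X_\reg$ such that $G_s=H$ for all $s\in\Sigma$ and $G\times\Sigma\to X$ is dominant.

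After translating $\Sigma$ and conjugating $H$, we may assume that $\mu(s_0)=0$ for some $s_0\in\Sigma$. Then $H=L^\C$ with $L=K\cap H$. By \eqref{eq:polar}, it suffices to show that $\Sigma'\setminus X(\mu)$ is pluripolar for every connected, relatively compact open set $\Sigma'\subset\Sigma$ containing $s_0$. Fix such a set, and fix $C>0$ with $|\mu|\le C$ on $\Sigma'$.

For $\xi\in\mathfrak l=\operatorname{Lie}(L)$, the form $d\mu^\xi$ vanishes at the points of $\Sigma$. Thus $\mu^\xi=0$ on $\Sigma$, and $\rho=0$ on $H\times\Sigma$. By Lemma~\ref{lem:KN}(1), both $\rho$ and $\rho_C$ descend to $Y\times\Sigma'$, where $Y=G/H$. We realise the affine variety $Y$ as a closed orbit $Gy_0$ in a $G$-module, with a $K$-invariant Hermitian norm such that $|y|\ge2$ on $Y$. Let $\ol Y$ be a smooth projective compactification with divisorial boundary, and fix a smooth volume form on $\ol Y$.

\smallskip\emph{Step 2: three estimates.}
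Let $O$ be a compact semialgebraic neighbourhood of $e$ in $G$. We claim that there are positive constants $A,b,c_1,c_2$ with
\begin{align}
\rho_C(y,s)&\le A\log|y|&&\text{for all }s\in\Sigma',\label{eq:e1}\\
\operatorname{vol}(Oy)&\ge|y|^{-b},\label{eq:e2}\\
\rho_C(y,s)&\ge c_1\log|y|-c_2&&\text{for all }s\text{ near }s_0.\label{eq:e3}
\end{align}
A locally bounded semialgebraic function on the closed set $Y$ is bounded by a power of $|y|$. Applying this to $y\mapsto\inf\{\|g^{-1}\|\mid gy_0=y\}$ and using Proposition~\ref{prop:cut}(1), we get \eqref{eq:e1}. Next, embed $\ol Y$ real-algebraically in a Euclidean space, and let $r(y)\le1$ be the largest radius such that the ball of that radius about $y$ in $\ol Y$ lies in $Oy$. The function $1/r$ is semialgebraic and locally bounded, which gives \eqref{eq:e2}.

For \eqref{eq:e3}, Mostow's decomposition writes every $y\in Y$ as $k\exp(it\xi)y_0$, with $k\in K$, $t\ge0$ and a unit vector $\xi\in\mathfrak l^\perp$. (If $\mathfrak l^\perp=0$, then $Y$ is a point and there is nothing to prove.) By Lemma~\ref{lem:KN}(2) we have $\rho(\exp i\xi,s_0)>0$. By compactness there is a $c>0$ with $\rho(\exp i\xi,s)\ge c$ for all such $\xi$ and all $s$ near $s_0$. Convexity gives $\rho(\exp it\xi,s)\ge ct$ for $t\ge1$. Since $\log|y|$ grows at most linearly in $t$, we obtain $\rho(y,s)\ge c_1\log|y|-c_2$. The quantity $\log|y|-\log|hy|$ is at most a constant times $\delta(h)$. After decreasing $c_1$, we therefore have
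\[
\rho(hy,s)+C\delta(h)\ge c_1\log|hy|-c_2+C\delta(h)\ge c_1\log|y|-c_2
\]
for all $h\in G$. This proves \eqref{eq:e3}.

\smallskip\emph{Step 3: propagation of integrability.}
Choose positive integers $l$ and $\kappa$ with $2l>b$ and $\kappa c_1\ge2l$, and put
\[
F(y,s)=|y|^{2l}e^{-\kappa\rho_C(y,s)} .
\]
Near a point of $\ol Y\times\Sigma'$, let $t$ be a local equation of $\ol Y\setminus Y$ and let $\varphi(s)$ be a local potential of $\omega$. For a large integer $m$, the function
\[
u=\kappa(\rho_C+\varphi)+2m\log|t|
\]
extends as a psh function across $\{t=0\}$, by Proposition~\ref{prop:cut} and \eqref{eq:e1}. For large $m$ we also have $|t|^{2m}|y|^{2l}=\sum_j|f_j|^2$ with finitely many holomorphic functions $f_j$. Then
\[
F=e^{\kappa\varphi}\sum_j|f_j|^2e^{-u}.
\]
Thus the set of points of $\ol Y\times\Sigma'$ near which $F$ is not integrable is locally the support of $(\mathscr I(u)+(f_j)_j)/\mathscr I(u)$. It is analytic by (P3). Its projection $E\subset\Sigma'$ is analytic because $\ol Y$ is compact. By \eqref{eq:e3}, $F$ is bounded for $s$ near $s_0$, so $s_0\notin E$. As $\Sigma'$ is connected, $E$ is nowhere dense.

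Cover $\ol Y\times(\Sigma'\setminus E)$ by countably many products of polydiscs and apply (P4). We find that $\int_YF(\cdot,s)<\infty$ for all $s\in\Sigma'$ outside a pluripolar set.

\smallskip\emph{Step 4: conclusion.}
Fix such an $s$. By Proposition~\ref{prop:cut}(3), there is a $c_3>0$ with $F(hy,s)\ge c_3F(y,s)$ for all $h\in O$ and $y\in Y$. Integrating over $Oy$ and using \eqref{eq:e2}, we see that $|y|^{2l-b}e^{-\kappa\rho_C(y,s)}$ is bounded on $Y$. Hence $\rho(\cdot,s)\ge\rho_C(\cdot,s)$ tends to infinity with $|y|$, and it attains a minimum at some point $gy_0$. By Lemma~\ref{lem:KN} we have $\mu(gs)=0$, so $s\in X(\mu)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:generic}}
We use induction on the dimension of the irreducible variety $Z=\ol{G\cdot f(B)}$. The map $G\times B\to Z$ is dominant. By \eqref{eq:polar} we may replace $X$ by $Z$, and we must show that $X\setminus X(\mu)$ is pluripolar if $X(\mu)\ne\emptyset$.

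By Proposition~\ref{prop:stable} we may assume that $\mu^{-1}(0)$ lies in $X'=X\setminus X_\gen$. Consider the constructible set
\[
T=\{(x,y)\in X\times X'\mid y\in\ol{Gx}\},
\]
with projections $p_1$ and $p_2$. Then $X(\mu)=p_1\bigl(p_2^{-1}(X(\mu))\bigr)$. Since $X(\mu)$ is open and non-empty, some piece $T_0$ of $T$ dominates $X$ and meets $p_2^{-1}(X(\mu))$. As $\dim X'<\dim X$, the induction hypothesis applies to $p_2|_{T_0}$, so $T_0\setminus p_2^{-1}(X(\mu))$ is pluripolar. This set contains $T_0\cap p_1^{-1}(X\setminus X(\mu))$, and \eqref{eq:polar} completes the proof.\qed

\begin{ex}
The algebraicity of $X$ is needed here. Let $\ol\Delta\subset\C$ be the closed unit disc, and let $\C^*$ act on the second coordinate $w$ of $X=\C^2\setminus(\ol\Delta\times\{0\})$. For the flat form and $\mu$ a multiple of $|w|^2$, the set $X(\mu)=(\C\setminus\ol\Delta)\times\C$ is not dense.
\end{ex}

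\section{Construction of the good quotients}\label{sec:envelope}

In this section $G$ may be disconnected. We prove Theorem~\ref{thm:alg} by gluing the quotients of \'etale slices. This way of building good quotients is that of Alper, Fedorchuk and Smyth \cite{AFS}. The finiteness statement is modelled on a theorem of Bia\l ynicki-Birula \cite{BB}, which we do not use.

\subsection{A finite system of slices}

\begin{lemma}\label{lem:slices}
For every algebraic $G$-variety $X$ there are an affine $G$-variety $W$ and an equivariant \'etale morphism $f\colon W\to X$ with the following property. Every $x\in X$ with reductive isotropy is the image of a point $w$ such that $Gw$ is closed and $G_w=G_x$.
\end{lemma}

\begin{proof}
The set of points with reductive isotropy is constructible. It is the union of countably many constructible sets, one for each conjugacy class of isotropy groups. As $\C$ is uncountable, only finitely many classes occur. Since we may take disjoint unions, it suffices to treat the points of $X_H=\{x\mid G_x=H\}$ for one reductive subgroup $H$.

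Let $x\in X_H$. By the slice theorem of Alper, Hall and Rydh \cite{AHR}, there are an affine $H$-variety $S$, an $H$-fixed point $s\in S$, and an equivariant \'etale morphism $f\colon W=G\times_HS\to X$ sending $[e,s]$ to $x$. Near $[e,s]$ the map $f$ is a biholomorphism that is equivariant for a maximal compact subgroup of $H$. Hence the constructible set $f(W^H)$ contains a neighbourhood, and so a Zariski neighbourhood, of $x$ in $X^H$.

If $w\in W^H$ and $f(w)\in X_H$, then $G_w=H$. All orbits in $W$ have dimension at least $\dim G/H$, so $Gw$ is closed. Finitely many of these Zariski neighbourhoods cover $X_H$, which proves the lemma.
\end{proof}

Fix such an $f$, and let $q\colon W\to A=W\hq G$ be the affine quotient. Since $X$ is separated, $W_2=W\times_XW$ is affine. Put $R=W_2\hq G$, and let $r=(r_1,r_2)\colon R\to A\times A$ be induced by the projections. Let $N\subset A\times A$ be the complement of the largest Zariski-open set over which
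\begin{enumerate}
\item[(a)] $r$ is proper and injective, and
\item[(b)] for $i=1,2$, the map $r_i$ is \'etale and the natural map $W_2\to W\times_{A,r_i}R$ is an isomorphism.
\end{enumerate}
All these objects depend only on $X$ and $f$.

\begin{lemma}\label{lem:glue}
Let $A_0\subset A$ be Zariski-open with $(A_0\times A_0)\cap N=\emptyset$. Put $W_0=q^{-1}(A_0)$ and $U=f(W_0)$. Then $U$ has a good quotient, and there is an \'etale surjection $A_0\to U\hq G$ with $W_0=U\times_{U\hq G}A_0$.
\end{lemma}

\begin{proof}
The map $R_0=r^{-1}(A_0\times A_0)\to A_0\times A_0$ is proper, injective and unramified, hence a closed immersion. If $f(q^{-1}(a))$ meets $f(q^{-1}(a'))$, then $(a,a')\in R_0$. Conversely, if $(a,a')\in R_0$, then these two sets are equal by (b). So $R_0$ is a closed \'etale equivalence relation, and $Q_0=A_0/R_0$ is a separated algebraic space.

The map $W_0\to Q_0$ descends along $f$ to an invariant morphism $U\to Q_0$. By (a) and (b), $f$ is injective on the fibres of $q$ over $A_0$. Together with the previous paragraph, this shows that the \'etale map $W_0\to U\times_{Q_0}A_0$ is bijective, hence an isomorphism. Being a good quotient is \'etale-local on the target, so $U\to Q_0$ is a good quotient.
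\end{proof}

\subsection{Comparison with the analytic quotient}
Now fix a K\"ahler structure and a momentum map. Write $\Omega=X(\mu)$, and let $\pi\colon\Omega\to Q$ be the analytic Hilbert quotient. Let $A_\Omega\subset A$ be the open set of points that have a neighbourhood $A'$ such that $f$ maps $q^{-1}(A')$ biholomorphically onto a saturated open subset of $\Omega$. By Lemma~\ref{lem:luna}, a point $a$ lies in $A_\Omega$ if and only if the closed orbit $Gw\subset q^{-1}(a)$ satisfies
\begin{equation}\label{eq:good}
f(w)\in\Omega,\qquad G_w=G_{f(w)},\qquad \bigl(\ol{Gf(w)}\setminus Gf(w)\bigr)\cap\Omega=\emptyset .
\end{equation}
By Lemma~\ref{lem:slices}, every closed orbit of $\Omega$ arises in this way. As $f(q^{-1}(A_\Omega))$ is saturated in $\Omega$, it follows that
\begin{equation}\label{eq:cover}
\Omega=f(q^{-1}(A_\Omega)).
\end{equation}

\begin{lemma}\label{lem:Ageneric}
The set $A_\Omega$ is generic in $A$.
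\end{lemma}

\begin{proof}
By \eqref{eq:polar} it suffices to consider an irreducible closed subvariety $B\subset A$ that meets $A_\Omega$. We show that each condition in \eqref{eq:good} fails only on a pluripolar subset of $B$. Note that every variety dominating $B$ has a non-empty open subset lying over $B\cap A_\Omega$.

Let $M$ be the constructible set of points of $q^{-1}(B)$ with closed orbit. It maps onto $B$. A piece of $M$ that dominates $B$ has points over $A_\Omega$, so it meets $f^{-1}(\Omega)$. By Theorem~\ref{thm:generic} and \eqref{eq:polar}, the first condition holds outside a pluripolar subset of $B$.

The second condition defines a constructible subset of $B$ that contains $B\cap A_\Omega$. It therefore holds on a dense Zariski-open subset.

For the third condition, consider the constructible set
\[
M'=\{(w,y)\mid w\in M,\ y\in\ol{Gf(w)}\setminus Gf(w)\}.
\]
Suppose that a piece of $M'$ dominates $B$ and contains a point with $y\in\Omega$. By Theorem~\ref{thm:generic}, such points are dense in this piece. One of them then lies over $A_\Omega$, contradicting \eqref{eq:good}. Hence the third condition can fail only on the images of the pieces that do not dominate $B$.
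\end{proof}

\begin{lemma}\label{lem:N}
The set $N$ does not meet $A_\Omega\times A_\Omega$.
\end{lemma}

\begin{proof}
Let $a_1,a_2\in A_\Omega$. Choose neighbourhoods $A_i'$ of $a_i$ such that $f$ identifies $q^{-1}(A_i')$ with $\pi^{-1}(Q_i)$, where $Q_i\subset Q$ is open. This identifies $A_i'$ with $Q_i$. Over $A_1'\times A_2'$, the space $W_2$ becomes $\pi^{-1}(Q_1\cap Q_2)$, and $r$ becomes the diagonal map $Q_1\cap Q_2\to Q_1\times Q_2$. This map is a closed embedding because $Q$ is Hausdorff. So (a) and (b) hold analytically over $A_1'\times A_2'$.

They then hold over a Zariski neighbourhood of $(a_1,a_2)$. Indeed, in either topology the non-properness locus of $r$ is the image of the boundary in a relative compactification in which $R$ is dense. The other conditions state that certain morphisms are injective, surjective or \'etale, and they fail over constructible sets.
\end{proof}

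\subsection{Proof of Theorem~\ref{thm:alg}}
Let $\mathscr F$ be the finite family consisting of the irreducible components of $A$ and of the closures of the two projections of each irreducible component of $N$. It does not depend on $\omega$ or $\mu$. Let $A_0$ be the complement in $A$ of those members of $\mathscr F$ that do not meet $A_\Omega$. There are only finitely many possibilities for $A_0$. We have $A_\Omega\subset A_0$, and $A_0\setminus A_\Omega$ is pluripolar in $A_0$ by Lemma~\ref{lem:Ageneric}.

Let $N'$ be an irreducible component of $N$. If both of its projections met $A_\Omega$, then by Lemma~\ref{lem:Ageneric} all points of $N'$ outside a pluripolar set would lie in $A_\Omega\times A_\Omega$. This contradicts Lemma~\ref{lem:N}. So one projection of $N'$ misses the open set $A_\Omega$, and so does its closure. Consequently $(A_0\times A_0)\cap N=\emptyset$.

By Lemma~\ref{lem:glue}, the Zariski-open set $U=f(q^{-1}(A_0))$ has a good quotient $\pi_U\colon U\to U\hq G$. The finitely many sets $U$ that arise in this way are the sets $U_j$ of the theorem. Let $P$ be the complement of the image of $A_\Omega$ in $U\hq G$. It is closed, and it is pluripolar because it lies in the image of $A_0\setminus A_\Omega$. By \eqref{eq:cover} and the last assertion of Lemma~\ref{lem:glue}, we have $\Omega=U\setminus\pi_U^{-1}(P)$. This proves (1), and (2) follows from the uniqueness of analytic Hilbert quotients.

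If $\mu^{-1}(0)$ is compact, then $(U\hq G)\setminus P$ is compact and dense in the Hausdorff space $U\hq G$. Hence $P=\emptyset$, which proves (3).\qed

\medskip
Pluripolar sets do occur, already for the simplest free action.

\begin{ex}\label{ex:polar}
Let $P\subset\C$ be a non-empty compact polar set, for instance a Cantor set of capacity zero. By Evans' theorem there is a subharmonic function $h$ on $\C$ that is harmonic outside $P$ and equals $-\infty$ on $P$. Let $M(x,y)$ be a regularised maximum: it is smooth, convex, non-decreasing in each variable, and equal to $\max(x,y)$ for $|x-y|\ge1$. On $X=\C\times\C^*$ put
\[
\varphi(z,w)=M(\log|w|,h(z))+|z|^2+|w|^2 .
\]
The first term equals $\log|w|$ near $P\times\C^*$. So $\varphi$ is smooth, strictly psh and invariant under rotation of $w$. For the action of $\C^*$ on $w$, a momentum map of $dd^c\varphi$ is
\[
\mu=\frac{\partial\varphi}{\partial\log|w|}-\frac12 .
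\]
For $z\notin P$ it increases from $-\frac12$ to $\infty$ along the orbit. For $z\in P$ it equals $\frac12+2|w|^2$. Hence $X(\mu)=(\C\setminus P)\times\C^*$ and $X(\mu)\hq\C^*=\C\setminus P$.
\end{ex}

\part{Applications}\label{part:app}

In this part $X$ is an arbitrary Hamiltonian $G$-space. A subset of a complex space is called \emph{constructible} if it is locally a finite union of differences of analytic sets. Such a set has analytic closure and contains a dense open subset of that closure. Proper holomorphic maps preserve constructibility, by the Chevalley--Remmert theorem. We refer to \cite[Chaps.~IV, V]{Loj} for these facts.

\section{Rosenlicht quotients}

\begin{prop}\label{prop:relation}
For every algebraic subgroup $H\subset G$, the orbit relation
\[
R_H=\{(x,hx)\mid x\in X,\ h\in H\}
\]
is constructible in $X\times X$. All $H$-orbits have analytic closure, and all isotropy groups $H_x$ are algebraic.
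\end{prop}

\begin{proof}
By Theorem~\ref{thm:mero}, the set $\ol\Gamma\cap(H\times X\times X)$ is constructible in $\ol G\times X\times X$. Its image under the proper projection to $X\times X$ is $R_H$. The orbits are slices of $R_H$, so they are constructible. The group $H_x$ is the fibre over $(x,x)$. It is constructible in $\ol G$, hence algebraic by Chow's theorem.
\end{proof}

For $H=G$ and smooth $X$, the statements on orbits and isotropy groups are due to \cite{GMO}. The statement on $R_H$ allows us to form quotients. Call a subset of an irreducible complex space \emph{thin} if it lies in a countable union of locally closed complex submanifolds of smaller dimension.

\begin{thm}\label{thm:ros}
Let $X$ be an irreducible Hamiltonian $G$-space and let $H\subset G$ be an algebraic subgroup. Then there is a dense, $H$-invariant open set $\Omega\subset X_\reg$ with thin complement such that $\Omega/H$ is a Hausdorff complex manifold and $\Omega\to\Omega/H$ is a holomorphic submersion.
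\end{thm}

\begin{proof}
Let $n=\dim X$. Let $X_1\subset X_\reg$ be the set of smooth points whose $H$-orbits have the maximal dimension $d$. Its complement is a nowhere dense analytic set. Put $R=R_H\cap(X_1\times X_1)$. This set is constructible and is the image of a map of constant rank $n+d$. Hence its closure $\ol R$ in $X_1\times X_1$ is analytic of pure dimension $n+d$.

Let $B$ be the union of the closure of $\ol R\setminus R$ and the singular locus of $\ol R$. It is a symmetric, $(H\times H)$-invariant analytic set of dimension less than $n+d$. Stratify $B$ by its iterated singular loci. On each stratum, the differential of the second projection $p_2$ annihilates the $d$-dimensional tangent spaces to the orbits in the first factor. Thus $p_2$ has rank less than $n$ there, and $p_2(B)$ is thin.

The set $p_2(B)$ need not be closed, so we remove only a part of it. Let $\tau\colon X_1\to[0,\infty)$ be continuous and proper. The function $\sigma(y)=\inf_{h\in H}\tau(hy)$ is invariant and upper semicontinuous. Put
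\[
E=\{y\in X_1\mid\text{there is an }x\text{ with }(x,y)\in B\text{ and }\tau(x)\le\sigma(y)+1\}.
\]
This set is invariant and thin. It is also closed. Indeed, let $y_j\to y$ with $y_j\in E$, and let $x_j$ be corresponding points. Then $\limsup\tau(x_j)\le\sigma(y)+1$. A subsequence of $(x_j)$ therefore converges, and its limit shows that $y\in E$.

Let $\Omega=X_1\setminus E$. Suppose that $(x,y)\in B\cap(\Omega\times\Omega)$. By symmetry we may assume $\sigma(x)\le\sigma(y)$. After moving $x$ in its orbit we have $\tau(x)\le\sigma(y)+1$, so $y\in E$, a contradiction.

Thus the orbit relation on $\Omega$ is a closed submanifold of $\Omega\times\Omega$. Its first projection is a submersion, since its composition with the surjection from $H\times\Omega$ is one. The theorem now follows from Godement's criterion \cite[Part~II, Chap.~III, \S12]{Serre}.
\end{proof}

For compact spaces \cite{Fuj,Lie} and for Stein spaces \cite{GM1}, the set $\Omega$ can be chosen analytically Zariski-open. We do not claim this in general.

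\section{Quotient maps and one-parameter subgroups}

\subsection{Meromorphy of quotient maps}
The following result is a counterpart, for arbitrary Hamiltonian spaces, of the Algebraicity Theorem of \cite{Gr2}. It applies in particular to the sets of semistable points of any two momentum maps, which may belong to different K\"ahler structures.

\begin{thm}\label{thm:maps}
Let $\Omega$ and $\Omega'$ be invariant open subsets of a Hamiltonian $G$-space $X$, with analytic Hilbert quotients $\pi\colon\Omega\to Q$ and $\pi'\colon\Omega'\to Q'$.
\begin{enumerate}
\item For every closed invariant analytic set $Z\subset\Omega$, the graph of $\pi|_Z$ has analytic closure in $X\times Q$.
\item If in addition $\pi(Z)$ is compact, then $Z$ has analytic closure in $X$. In particular, this holds for the fibres of $\pi$.
\item The set $\{(\pi(x),\pi'(x))\mid x\in\Omega\cap\Omega'\}$ has analytic closure in $Q\times Q'$.
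\end{enumerate}
\end{thm}

\begin{proof}
By Proposition~\ref{prop:relation}, the closure of $R_G\cap(X\times Z)$ in $X\times\Omega$ is analytic. It is invariant under the action of $G$ on the second factor, for which $\mathrm{id}\times\pi$ is an analytic Hilbert quotient. Its image in $X\times Q$ is therefore closed and analytic. This image contains the graph of $\pi|_Z$ as a dense subset, which proves (1).

If $\pi(Z)$ is compact, the closure of the graph is proper over $X$, and its image is $\ol Z$. This gives (2). For (3), apply the argument for (1) to $R_G\cap(\Omega\times\Omega')$ and to the quotient $\pi\times\pi'$ by $G\times G$.
\end{proof}

\subsection{A Hilbert--Mumford criterion}
Our last application extends Mumford's properness criterion \cite[Prop.~2.4]{MFK} to Hamiltonian spaces. Theorem~\ref{thm:mero} supplies the curve on which his argument relies.

\begin{thm}\label{thm:HM}
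Let $X$ be a Hamiltonian $G$-space. Suppose that $x_j\to x$ and $g_jx_j\to y$ in $X$, and that $(g_j)$ has no convergent subsequence in $G$. Then there are a non-trivial algebraic homomorphism $\lambda\colon\C^*\to G$ and a germ of a holomorphic map $\gamma\colon(\C,0)\to X$ with
\[
\gamma(0)\in Gx,\qquad\lim_{t\to0}\lambda(t)\gamma(t)\in Gy .
\]
In particular, $G$ acts properly on $X$ if and only if every one-dimensional algebraic subtorus of $G$ does.
\end{thm}

\begin{proof}
A subsequence of $(g_j)$ converges to a point $p\in\partial G$, and $(p,x,y)\in\ol\Gamma$. By Theorem~\ref{thm:mero}, there is a holomorphic disc $(g(t),x(t),y(t))$ in $\ol\Gamma$ that is centred at this point and lies in $\Gamma$ for $t\ne0$. The matrix $g(t)$ is meromorphic at $0$.

By the Cartan--Iwahori decomposition \cite[Chap.~2, \S1]{MFK}, we have $g(t)=a(t)\lambda(t)b(t)$ with $a,b\in G(\C[[t]])$ and a one-parameter subgroup $\lambda$. It is non-trivial because $p\notin G$. Choose a convergent $G$-valued germ $b_1$ that agrees with $b$ to high order. Then
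\[
a_1=g\,b_1^{-1}\lambda^{-1}=a\,\lambda(bb_1^{-1})\lambda^{-1}
\]
is convergent and has no pole. For $\gamma(t)=b_1(t)x(t)$ we obtain $\lambda(t)\gamma(t)=a_1(t)^{-1}y(t)$, which proves the first assertion.

If the $G$-action is not proper, then sequences as in the statement exist, and the action of $\lambda(\C^*)$ is not proper. The converse holds because subtori are closed subgroups.
\end{proof}

\end{document}
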